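# A SHARP STABILITY CONDITION FOR THE PLASMA-VACUUM INTERFACE PROBLEM

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the free interface between an ideal compressible plasma and a vacuum carrying a magnetic field, in three dimensions and without surface tension. Secchi and Trakhinin proved local well-posedness when the two magnetic fields are nowhere collinear on the interface. We allow them to be collinear, or to vanish, on an arbitrary set. Local existence and uniqueness are proved under a pointwise condition on the Rayleigh–Taylor coefficient and on first derivatives of the fields. In particular, it suffices that the Rayleigh–Taylor sign condition holds where non-collinearity fails, as conjectured by Trakhinin. Our condition also admits data violating both classical conditions. It is sharp: apart from borderline cases, its failure makes the linearized problem ill-posed.

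## 1. Introduction

Smooth flows of an ideal compressible plasma obey

$$
\begin{gathered}
\frac{d\rho}{dt}+\rho\operatorname{div}v=0,\qquad \rho\frac{dv}{dt}-(H\cdot\nabla)H+\nabla q=0,\qquad \frac{dS}{dt}=0,\\
\frac{dH}{dt}-(H\cdot\nabla)v+H\operatorname{div}v=0,\qquad \operatorname{div}H=0 .
\end{gathered}\tag{1}
$$

Here $d/dt=\partial_t+v\cdot\nabla$, the unknowns $\rho,v,H,S$ are the density, velocity, magnetic field and entropy, and $q=p+\frac12|H|^2$ is the total pressure. The equation of state $\rho=\rho(p,S)$ is smooth, and we require, up to the boundary of the plasma,

$$\rho>0,\qquad \rho_p>0.\tag{2}$$

The vacuum field $\mathcal H$ is curl-free and divergence-free. The interface $\Gamma(t)$ moves with the plasma. If $n$ is its unit normal pointing into the plasma, then

$$q=\tfrac12|\mathcal H|^2,\qquad H\cdot n=\mathcal H\cdot n=0\qquad\text{on }\Gamma(t).\tag{3}$$

This is the classical confinement model of [2]. Trakhinin [21] singled out two stability conditions for it, non-collinearity and the Rayleigh–Taylor sign condition:

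$$H\times\mathcal H\ne0,\tag{4}$$

$$\mathfrak a:=n\cdot\nabla\big(q-\tfrac12|\mathcal H|^2\big)>0 .\tag{5}$$

Secchi and Trakhinin [17, 18] solved the nonlinear problem when (4) holds everywhere. Under (5), Trakhinin and Wang [23] solved it for $\mathcal H\equiv0$; see also [9]. The two-dimensional problem is treated in [12]. For incompressible plasmas, see [11, 20] under (4), and [3, 4] under (5) with axial symmetry or with $\mathcal H\equiv0$. A recent account of the subject is in [19].

In [22] Trakhinin obtained a linear a priori estimate under (5) for nonzero fields that are collinear everywhere. He showed that the problem with frozen coefficients is ill-posed when (4) and (5) both fail. He also conjectured that the nonlinear problem is well-posed if (5) holds at the points where (4) fails. As far as we know, this has remained open even when (5) holds on the whole interface.

The difficulty can be seen in the model equation for a short-wave displacement $\phi$ of the interface,

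$$\rho\,\frac{d^2\phi}{dt^2}-(H\cdot\nabla)^2\phi-(\mathcal H\cdot\nabla)^2\phi+\mathfrak a|\nabla|\phi=0 .\tag{6}$$

Where (4) fails, this equation is only weakly hyperbolic. Since $\mathcal H$ is not frozen into the flow, the natural energy does not control its own time derivative, even if $\mathfrak a>0$.

**1.1. The reference domain.** We keep the geometry of [18]. Let $\Omega=(-1,1)\times\mathbb T^2$, $\Gamma_\pm=\{x_1=\pm1\}$, $\Omega^\pm=\Omega\cap\{\pm x_1>0\}$ and $\Gamma=\{x_1=0\}$. Initially the plasma fills $\{x_1>\varphi_0(x')\}$, where $|\varphi_0|<1$. On the walls,

$$v_1=H_1=0\ \text{ on }\Gamma_+,\qquad (-1,0,0)\times\mathcal H=\mathfrak J\ \text{ on }\Gamma_- .$$

The given current $\mathfrak J$ is tangential and has zero surface divergence. At each time, $\mathcal H$ is uniquely determined by $\Gamma(t)$ and $\mathfrak J(t)$ through an elliptic problem [18, Theorem 13].

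**1.2. An equivalent formulation in the fixed domain.** We use Lagrangian coordinates, as in [4, 9]. Fix a diffeomorphism $\eta_0$ of $\overline\Omega$ that is the identity near $\Gamma_\pm$ and maps $\Gamma$ onto $\Gamma(0)$. Let $\eta(t,y)$, $y\in\Omega^+$, be the flow of $v$ with $\eta(0)=\eta_0$, and let $J=\det\nabla\eta$. Compositions with $\eta$ are not indicated.

By (1), the quantities $\rho_*=J\rho$, $S$ and $b=J(\nabla\eta)^{-1}H$ do not depend on $t$. Moreover $\operatorname{div}b=0$, and $b_1=0$ on $\Gamma\cup\Gamma_+$. With $Z=b\cdot\nabla$ we have $\rho=\rho_*/J$ and $H=J^{-1}Z\eta$, so $q$ and $\mathcal H$ are determined by $\eta$. Put

$$\mathbb B(\eta)=\big(q-\tfrac12|\mathcal H|^2\big)\big|_\Gamma,\qquad 
\mathbb L(\eta)=\rho_*\partial_t^2\eta-ZH+J(\nabla\eta)^{-T}\nabla\big(q-\mathbb B(\eta)\big),$$

where $\mathbb B(\eta)$ is extended to $\Omega^+$ independently of $y_1$. The problem becomes

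$$\mathbb P(\eta):=(\mathbb L(\eta),\mathbb B(\eta))=0,\qquad \eta_1|_{\Gamma_+}=1,\qquad(\eta,\partial_t\eta)|_{t=0}=(\eta_0,v_0).\tag{7}$$

Inserting $\mathbb B$ in $\mathbb L$ does not change the solutions. It will let us invert the exact linearization.

The momentum equation in (1) determines the derivatives $\partial_t^j\eta(0)$ from the data. The data are *compatible up to order* $n_*$ if, with these derivatives, $\partial_t^j\mathbb B(\eta)$ and $\partial_t^j(\eta_1-1)|_{\Gamma_+}$ vanish at $t=0$ for $j\le n_*$. We always assume that $H_0$ is divergence-free and tangent to the boundary of the plasma.

## 2. Function spaces

Fix an even function $\theta\in C_0^\infty(-2,2)$ that equals $1$ on $[-1,1]$, is nonincreasing on $\mathbb R_+$, and has $\sqrt{1-\theta^2}$ smooth. We write $e_\pm=\max(\pm e,0)$.

**2.1. Anisotropic Sobolev spaces.** Let $\varsigma=y_1(1-y_1)$ and $\partial=(\partial_t,\partial_2,\partial_3)$. The operator $\varsigma^j\partial_1^{j+k}\partial^\alpha$ has *weight* $j+2k+|\alpha|$. The norm $\|\cdot\|_l$ of $H_*^l((-\infty,T]\times\Omega^+)$ is the sum of the $L^2$ norms of the derivatives of weight at most $l$.

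We have $H^3_*\subset L^\infty$ [18, Theorem 41]. On functions vanishing in the past, that is for $t<0$, there are smoothing operators with

$$\|S_\Theta f\|_{l'}\lesssim\Theta^{l'-l}\|f\|_l,\qquad\|f-S_\Theta f\|_l\lesssim\Theta^{l-l'}\|f\|_{l'}\qquad(l\le l',\ \Theta\ge1)$$

[18, Lemma 22]. These facts give the usual interpolation and product inequalities.

**2.2. Symbols.** The basic estimate concerns functions of $z=(t,s,y')\in\mathbb R^2\times\mathbb T^2$, where $s$ is an auxiliary variable. Let $(\tau,\sigma,\xi)$ be the dual variables. For $\gamma\ge1$ set

$$
\begin{gathered}
\mathsf p=\gamma+i\tau,\quad\lambda=(1+|\xi|^2)^{1/2},\quad \nu^2=\gamma^2+\tau^2+\sigma^2,\quad m^2=\gamma^2+\lambda,\quad\omega^2=\nu^2+\lambda,\\
\mathsf h=\omega^{-1}+\lambda^{-1},\qquad\mathsf w=(\lambda\mathsf h)^{-1/2},\qquad \mathsf q=m^2\omega^{-2}+\gamma\omega^{-1}.
\end{gathered}
$$

Note that $\lambda^{-1/4}\lesssim\mathsf w\le1$. For a weight $\mathsf m$, the class $S(\mathsf m)$ is defined by

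$$|\partial_z^\alpha\partial_{\tau,\sigma}^{\alpha'}\partial_\xi^{\alpha''}A|\lesssim\mathsf m\,\omega^{-|\alpha'|}\lambda^{-|\alpha''|},$$

uniformly in $\gamma$. A symbol is *slow* if it does not depend on $(\tau,\sigma)$, and $R_j$ denotes any slow symbol in $S(\lambda^j)$. Homogeneous symbols are modified near $\xi=0$. A symbol and its Weyl quantization are denoted by the same letter. The notations $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2$.

We use the following facts from the Weyl–Hörmander calculus [6, §§18.5–18.6]. They also hold for operator-valued symbols, and with $\nu$ in place of $\omega$.

- Each successive term in the composition formula gains a factor $\mathsf h$. In commutators only the odd terms survive.
- If $A\in S(\mathsf m)$, then $\|\mathsf m_1Af\|\lesssim\|\mathsf m_1\mathsf mf\|$ for any product $\mathsf m_1$ of powers of the weights $\lambda,m,\omega,\mathsf h,\mathsf q$.
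- If $A\in S(\mathsf m)$ is a nonnegative Hermitian matrix, then $\langle Af,f\rangle\ge-C\|(\mathsf{mh})^{1/2}f\|^2$ (the sharp Gårding inequality).

For the finitely many classes used below, these statements involve a fixed number $n_0$ of derivatives of the symbols. Only these derivatives need to be bounded.

## 3. Main result and discussion

Call a unit vector $k$ tangent to the interface *degenerate* if $H\cdot k=\mathcal H\cdot k=0$. Such vectors exist exactly where (4) fails. For degenerate $k$ put

$$\mathfrak e=\rho\Big(k\cdot\Big(\frac{d\mathcal H}{dt}-(\mathcal H\cdot\nabla)v\Big)\Big)^2-\Big(k\cdot\big((H\cdot\nabla)\mathcal H-(\mathcal H\cdot\nabla)H\big)\Big)^2 .$$

At $t=0$ this number is determined by the data and $\mathfrak J$. Our stability condition is that, for every degenerate $k$,

$$\text{either}\quad\mathfrak e>0,\qquad\text{or}\quad\mathfrak e\le0\ \text{ and }\ \mathfrak a+\sqrt{-\mathfrak e}>0 .\tag{8}$$

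Equivalently, $\mathfrak S(\mathfrak a,\mathfrak e)>0$, where $\mathfrak S(a,e)=\max(e,\,a+\sqrt{e_-})$.

**Theorem 1.** *For every sufficiently large integer $l$ there is an integer $n_*$ with the following property. Let the initial data and $\mathfrak J$ be of class $C^{2n_*}$ and compatible up to order $n_*$. Assume (2) and (8) at $t=0$. Then, on some time interval $[0,T_1]$, problem (7) has a unique solution $\eta\in H^l_*$. If the data are $C^\infty$ and compatible to all orders, the solution is $C^\infty$.*

Condition (8) is void where (4) holds, and it follows from (5). This settles the conjecture of [22].

**Corollary 2.** *The conclusion of Theorem 1 holds if (8) is replaced by the requirement that each point of the initial interface satisfies (4) or (5).*

In the $(\mathfrak a,\mathfrak e)$-plane, the complement of the region (8) is the closure of the region

$$\mathfrak e<0,\qquad\mathfrak a+\sqrt{-\mathfrak e}<0 .\tag{9}$$

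**Theorem 3.** *Let smooth compatible data satisfy (2), and let (9) hold at $t=0$ for one degenerate $k$. Let $\eta$ be smooth, with $\eta_1|_{\Gamma_+}=1$, and solve (7) at least to infinite order at $t=0$. Then for all small $t_0>0$ and all $d$, the estimate*

$$\|\zeta\|_0\le C\|\mathbb P'(\eta)\zeta\|_d\qquad\text{on }\{t\le t_0\}$$

*fails, whatever $C$, for some smooth $\zeta$ that vanishes in the past and has $\zeta_1|_{\Gamma_+}=0$.*

The traces of $\rho,v,H$ and the current $\mathfrak J$ determine $\mathfrak e$, while $\mathfrak a$ can be prescribed freely. Indeed, the compatibility condition of order $j\ge1$ can be solved for the $j$-th normal derivative of $v\cdot n$ if $j$ is odd, and of $q$ if $j$ is even. So Theorem 1 covers data with collinear points at which $\mathfrak a<0$. This does not contradict [22], since freezing the coefficients replaces $\mathfrak e$ by $0$.

Theorem 1 also removes the smallness of $\varphi_0$ assumed in [18]. We have not optimized the number of derivatives, and for non-collinear data [18] needs fewer. The boundary curve of the region (8) is left open, and Theorem 3 concerns only the linearized problem.

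For (6), the inequality $\mathfrak e>0$ expresses effective hyperbolicity. The second alternative in (8) is the strict form of the condition of Ivrii–Petkov and Hörmander [5, 7]. The main difficulty is that $\mathfrak e$ may change sign in an arbitrary way. Such transitions are delicate already for scalar equations; see [14], where a transition across a hypersurface is treated in Gevrey classes.

We regard (6) as a Klein–Gordon equation in a strong external field and estimate its charge instead of its energy. The tools are symmetrizers in the manner of Kreiss [8], a positive commutator in the manner of Mourre [13], and Agmon-type estimates in the region separating positive from negative frequencies.

Section 4 derives the linearized problem. Sections 5 and 6 prove the basic estimate, and Section 7 proves the tame estimate. Theorem 1 is proved in Sections 8 and 9, and Theorem 3 in Section 10.

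## 4. The linearized problem

**4.1. Basic state.** Until the end of Section 8 the data are $C^\infty$, and $\mathfrak J$ is extended to negative times. Borel's lemma gives a smooth $\eta^a$ with the prescribed derivatives at $t=0$ and with $\eta^a_1|_{\Gamma_+}=1$. Then $\mathbb P(\eta^a)$ vanishes to infinite order at $t=0$.

For a map that is not a solution we define $\mathfrak a$ with $\tilde q=q-\mathbb B(\eta)$ in place of $q$. By compactness, (8) is an open condition. Fix $T>0$ such that, for $|t|\le6T$, the map $\eta^a$ is an embedding that stays away from $\Gamma_-$ and satisfies (2) and (8).

A *basic state* is $\eta=\eta^a+\psi$, where $\psi$ is smooth on $\{t\le T\}$, vanishes in the past, has $\psi_1|_{\Gamma_+}=0$, and is small in $H_*^d$. Here $d$ is a fixed large integer. We extend $\psi$ by Seeley's operator so that it vanishes for $t\ge2T$. Then $\eta$ has the properties just listed for $\eta^a$, uniformly in $\psi$.

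**4.2. Linearized problem.** For a variation $\zeta$ of $\eta$ put

$$w=J(\nabla\eta)^{-1}\zeta,\quad V=\partial_tw,\quad\beta=Zw-(w\cdot\nabla)b-b\operatorname{div}w,\quad\phi=w_1|_\Gamma .$$

Since $\beta=\nabla\times(w\times b)$, we have $\operatorname{div}\beta=0$ and $\beta_1|_\Gamma=\operatorname{div}'(b\phi)$, where $\operatorname{div}'$ acts in $y'$. Let $\pi$ be the variation of $\tilde q$ minus $\zeta\cdot\nabla_x\tilde q$. This is Alinhac's good unknown [1]. Finally set

$$G=J^{-3}(\nabla\eta)^T\nabla\eta,\qquad\mu=\rho J^2,\qquad\mathsf c=\rho/(J\rho_p).$$

Below, $O(\cdot)$ denotes a linear function of its arguments with smooth coefficients. The variation of $J$ is $\operatorname{div}w$, that of $H$ is $J^{-2}(\nabla\eta)\beta+O(w)$, and that of $\nabla_x\tilde q$ is $\nabla_x\pi+O(w)$. Thus, if $\mathbb P'(\eta)\zeta=(g,g_0)$, then

$$
\begin{aligned}
\mu G\,\partial_t^2w-GZ\beta+\nabla\pi&=O(w,V,\beta,\pi,g,g_0),\\
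\pi&=-\mathsf c\operatorname{div}w+b\cdot G\beta+O(w)-g_0 .
\end{aligned}\tag{10}
$$

On $\Gamma$ write $\mathbf N=\partial_2\eta\times\partial_3\eta$ and $\mathcal H=h_2\partial_2\eta+h_3\partial_3\eta$, and let $Y\phi=\operatorname{div}'(h\phi)$. Then $\zeta\cdot\mathbf N=\phi$. The Eulerian variation of $\mathcal H$ is the gradient of a harmonic function vanishing on $\Gamma_-$. By (3), the derivative of this function along $\mathbf N$ is $Y\phi$. Its trace is therefore $\Lambda Y\phi$, where $\Lambda$ is the Neumann-to-Dirichlet operator, a symmetric classical pseudodifferential operator of order $-1$.

The identity $\tilde q=\frac12|\mathcal H|^2$ holds on $\Gamma$ for every $\eta$. Varying it gives

$$\pi+\mathcal V\phi=0\ \text{ on }\Gamma,\qquad\mathcal V=Y^*\Lambda Y+a,\quad a=\mathfrak a/|\mathbf N|;\qquad w_1=0\ \text{ on }\Gamma_+ .\tag{11}$$

Conversely, (10) and (11) imply $\mathbb P'(\eta)\zeta=(g,g_0)$.

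**4.3. An equivalent formulation.** Let $\Phi_s$ be the flow of $b$. It preserves volume and both components of $\partial\Omega^+$. We relabel the particles, replacing $\eta$ by $\eta\circ\Phi_s$, and treat $s$ as a new variable. Thus $\pi$ is pulled back as a function, $w,V,\beta,h$ as vector fields, and $\phi$ as a density. We call this operation the *lift*. It turns the Lie derivative along $b$ into $\partial_s$, even where $b$ vanishes.

After the lift and multiplication by $e^{-\gamma t}\theta(s)$, the vector $U=(\pi,V,\beta)$ solves a system of the form

$$
\begin{aligned}
\mathsf c^{-1}(\mathsf p\pi-b\cdot G\,\mathsf p\beta)+\operatorname{div}V&=F_1,\\
G(\mu\,\mathsf pV-\partial_s\beta)+\nabla\pi&=F_2,\\
G(\mathsf p\beta-\partial_sV)-\mathsf c^{-1}Gb\,(\mathsf p\pi-b\cdot G\,\mathsf p\beta)&=F_3,\\
(\partial_s-Z)\pi=F_4,\qquad\operatorname{div}\beta&=0 .
\end{aligned}\tag{12}
$$

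Terms of order zero are included in $F$. The first three lines form a symmetric hyperbolic system. Its coefficient $A_0$ of $\mathsf p$ is the matrix of the form $\mathsf c^{-1}|\pi-b\cdot G\beta|^2+\mu\bar V\cdot GV+\bar\beta\cdot G\beta$.

With $(G^{ij})=G^{-1}$ and summation over $i,j=2,3$, define

$$\mathsf k=\big(G^{11}G^{ij}\xi_i\xi_j-(G^{1j}\xi_j)^2\big)^{1/2},\qquad\mathsf K=\mu/\mathsf k .$$

On $\Gamma$ let $\hat k$ be the tangent vector with $\hat k\cdot\partial_j\eta=\xi_j$. Then $\mathsf k=J^2|\mathbf N||\hat k|$, and the principal symbol of $\Lambda$ is $(|\mathbf N||\hat k|)^{-1}=\mathsf K/\rho$. Hence

$$\mathcal V=\mathsf X^2+a+R_{-1/2}\mathsf X+R_{-1},\qquad\mathsf X=\mathsf K^{1/2}X,\quad X=\rho^{-1/2}h\cdot\xi .\tag{13}$$

The field $\partial_th$ represents $d\mathcal H/dt-(\mathcal H\cdot\nabla)v$, and $\partial_sh$ represents the Lie bracket $[JH,\mathcal H]$. Consequently, where $b\cdot\xi=h\cdot\xi=0$,

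$$a/\mathsf K=\mathfrak a\,|\hat k|/\rho,\qquad X_t^2-X_s^2/\mu=\mathfrak e\,|\hat k|^2/\rho^2 .\tag{14}$$

## 5. The basic a priori estimate

In Sections 5 and 6 we consider (12) on $\mathbb R^2\times\Omega^+$ for arbitrary coefficients with bounded derivatives, such that $G,\mu,\mathsf c$ are uniformly positive and $b_1=0$ on $\partial\Omega^+$. The boundary conditions are

$$V_1=\mathsf p\phi,\quad\beta_1=\partial_s\phi+g_1,\quad\pi+(\mathsf X^2+a)\phi=g_2\ \text{ on }\Gamma,\qquad V_1=\beta_1=0\ \text{ on }\Gamma_+ .\tag{15}$$

Here $X\in S(\lambda)$ and $a\in S(1)$ are real slow symbols, and $\mathsf X=\mathsf K^{1/2}X$. We assume that

$$\mathfrak S\Big(\frac a{\mathsf K\lambda},\ \frac{X_t^2-X_s^2/\mu}{\lambda^2}\Big)\ge c>0\qquad\text{for }|\xi|\ge1/c .\tag{16}$$

Put

$$\mathcal N=\|\nu^{-1/2}U\|+\|\mathsf w\phi\|+\|\omega^{-1/2}\mathsf X\phi\|,\qquad\mathcal G=\|\nu^{-1/2}F\|+\|\mathsf wg_1\|+\|\mathsf w^{-1}g_2\| .$$

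Since $\mathsf h\lesssim\omega^{-1}+\mathsf w^2/\lambda$ and $\mathsf h\lesssim\mathsf w^2$, we have

$$\|\mathsf w^{-1}\lambda^{-1/2}\mathsf X\phi\|+\|\mathsf w^{-1}\lambda^{-1/2}\phi\|\lesssim\mathcal N .\tag{17}$$

**Theorem 4.** *There is $\gamma_0$ such that every $H^3$ solution of (12), (15) satisfies $\gamma^{1/3}\mathcal N\le\mathcal G$ for $\gamma\ge\gamma_0$. The number $\gamma_0$ depends only on the positivity constants and on bounds for finitely many derivatives of the coefficients.*

We assume $\mathcal N=1$ and $\mathcal G\le\gamma^{1/3}$, and reach a contradiction for large $\gamma$. The symbols $o(\cdot)$ and $O(\cdot)$ now refer to $\gamma\to\infty$ and are uniform. For boundary functions, $g\equiv g'$ means $\|\mathsf w^{-1}(g-g')\|\lesssim\gamma^{1/3}$.

Let $\chi$ be smooth and odd, with $|\chi|\le1$, $\chi(x)/x>0$, and $\chi(x)=\operatorname{sgn}x$ for $|x|\ge c_0$. The constant $c_0$ is small; it is restricted in (21) and in the proof of Lemma 8. Put $A_1=\chi(\tau/\omega)$.

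**5.1. The equation on the interface.** Let $\theta_0=\theta(\gamma^{1/3}\nu/\lambda)$, $\theta_1=(1-\theta_0^2)^{1/2}$ and $\phi_j=\theta_j\phi$. Both cutoffs belong to $S(1)$, and

$$
\begin{aligned}
&\omega\lesssim\gamma^{-1/3}\lambda,\quad\mathsf h\approx\omega^{-1},\quad\mathsf q\,\omega^2/\lambda\lesssim\gamma^{2/3}&&\text{on }\operatorname{supp}\theta_0,\\
&\nu^2\ge\lambda,\quad\mathsf w^{-2}\lesssim\gamma^{1/3}&&\text{on }\operatorname{supp}\theta_1 .
\end{aligned}\tag{18}
$$

Hence $[\mathsf X,\theta_j]\in\gamma^{1/3}S(\lambda^{-1/2})$. By (15) and (17),

$$\theta_j\pi+(\mathsf X^2+a)\phi_j\equiv0 .\tag{19}$$

Introduce

$$
\begin{gathered}
\mathcal D=\mathsf K(\mathsf p^2+\sigma^2/\mu),\qquad\mathsf r=\mathcal D\phi_0-\theta_0\pi|_\Gamma,\qquad Q=a/\mathsf K+\mathsf p^2+\sigma^2/\mu,\\
u=\mathsf K^{1/2}\phi_0,\qquad\dot u=iXu,\qquad r=(X^2+Q)u,\qquad\|u\|_*^2=\|\omega^{1/2}u\|^2+\|\omega^{-1/2}\dot u\|^2 .
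\end{gathered}
$$

Then $\|u\|_*\lesssim1$, and (19) gives $\mathsf K^{1/2}r\equiv\mathsf r$. We write

$$Q=Q_r+2i\gamma\tau,\qquad Q_r=c_*m^2-L\underline L,\qquad L=\tau+\mu^{-1/2}\sigma,\quad\underline L=\tau-\mu^{-1/2}\sigma,$$

where $c_*=(\gamma^2+a/\mathsf K)/m^2$. For any symbol $A$ let

$$A'=-X_t\,\partial_\tau A-X_s\,\partial_\sigma A .$$

Define the bounded slow symbols $\mathsf f=L'/m^2$, $\underline{\mathsf f}=\underline L'/m^2$ and $e=\mathsf f\,\underline{\mathsf f}$.

If $(a_1,e_1)$ are the arguments of $\mathfrak S$ in (16) and $x=\lambda/m^2\in[0,1]$, then $(c_*,e)=(1-x+xa_1,\ x^2e_1)$. So compactness gives

$$\mathfrak S(c_*,e)\ge c>0\qquad\text{near }\operatorname{supp}\theta_0 .\tag{20}$$

We take $c_0$ so small that

$$-L\underline L\gtrsim\omega^2\qquad\text{if }|\tau|\le2c_0\omega\text{ and }\omega\ge2m .\tag{21}$$

A real symbol $B$ is called *timelike* if its first $n_0$ derivatives obey the bounds of $S(e^{n_1}/\omega)$ and it is supported where

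$$e>0,\qquad L\underline L\ge c\,e\,\omega^2,\qquad\omega^2\le c_1e\lambda^2 .$$

Here $n_1$ is a fixed large integer and $c_1$ is small in terms of $c$.

**Lemma 5.** *We have $\|\omega^{-1/2}\mathsf q\,r\|\lesssim\gamma^{2/3}$. If $B$ is timelike, then $\operatorname{Re}\langle r,B\dot u\rangle=O(\gamma^{2/3})$.*

*Proof.* We take a Laplace transform in $y_1$. Multiply $U$ by $\theta(4y_1)$, which only adds terms of order zero to (12). Let $\Theta\in S(1)$ and $\varkappa\in S(\lambda)$, with $\operatorname{Re}\varkappa\gtrsim\lambda$. Using the left quantization $\operatorname{Op}$, put

$$\mathcal L_\Theta f=\int_0^1\operatorname{Op}(\Theta\,\mathrm e^{-\varkappa y_1})\,\theta_0f\,dy_1 .$$

The exponential is an $L^2(dy_1)$-valued symbol of size $\lambda^{-1/2}$. Therefore $\|\mathsf w^{-1}\mathcal L_\Theta f\|\lesssim\|\omega^{-1/2}f\|$, and each factor $y_1$ gains $\lambda^{-1}$. Also

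$$\mathcal L_\Theta\partial_1f=\mathcal L_{\Theta\varkappa}f-\operatorname{Op}(\Theta)\theta_0f|_\Gamma .$$

Freezing a coefficient of (12) at $y_1=0$ and moving it into $\Theta$ leaves a remainder that is smaller by a factor $\omega^{-1}$. For the coefficients of $\mathsf p$ and $\partial_s$ this remainder is $\equiv0$. The same holds for $Z\pi$ if $\Theta\in S(\omega/\lambda)$. We may therefore combine the equations algebraically, replacing $\nabla$ by $\mathbf k=(\varkappa,i\xi)$ and keeping the boundary terms.

Let $\mathrm E_1,\dots,\mathrm E_5$ be the five left-hand sides in (12). Put $\pi_*=\mathsf c^{-1}(\pi-b\cdot G\beta)$, $\tilde{\mathsf k}=(G^{-1}\mathbf k)_1$ and $\Sigma=\mathsf c(\mu\mathsf p^2+\sigma^2)+\mu\mathsf p^2\,b\cdot Gb$. Then

$$
\begin{aligned}
G^{-1}\mathbf k\cdot\mathrm E_2-\mu\mathsf p\,\mathrm E_1+i\sigma\mathrm E_5&=\frac{\tilde{\mathsf k}^2-\mathsf k^2}{G^{11}}\,\pi-\mu\mathsf p^2\pi_*+\big(\mu\mathsf pV_1-i\sigma\beta_1-\tilde{\mathsf k}\pi\big)\big|_\Gamma,\\
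i\sigma\,b\cdot\mathrm E_2+\mu\mathsf p\,b\cdot\mathrm E_3+i\sigma\mathrm E_4&=\mu\mathsf p^2\pi-\Sigma\pi_* .
\end{aligned}\tag{22}
$$

First choose $\varkappa$ so that $\tilde{\mathsf k}=\mathsf k$, and divide the first line by $\mathsf k$. By (15), $\mathsf r\equiv\mathcal L_{\mu\mathsf p^2/\mathsf k}\pi_*$. With (18) this proves the first assertion.

Now let $B$ be timelike. On its support $|\Sigma|\gtrsim L\underline L\gtrsim e\omega^2$, so we can choose $\varkappa$ with

$$\tilde{\mathsf k}=\big(\mathsf k^2+G^{11}\mu^2\mathsf p^4/\Sigma\big)^{1/2}.$$

Subtract $\mu\mathsf p^2/\Sigma$ times the second line of (22) from the first. The interior terms cancel. Multiply the result by $\omega B/\tilde{\mathsf k}$; the factor $e^{n_1}$ absorbs all negative powers of $e$ in the symbol estimates. Composition remainders acting on $\mathsf r$ are controlled by the first assertion, since $\omega^{-1}\le\mathsf q/\gamma$. We obtain

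$$\|\omega^{1/2}(Br-B_1u)\|\lesssim\gamma^{1/3},\qquad B_1=B\,(\mathsf p^2+\sigma^2/\mu)(1-\mathsf k/\tilde{\mathsf k})\in S(\omega^3/\lambda^2).$$

The symbol $B_1$ becomes real when $\mathsf p$ is replaced by $i\tau$, so $\operatorname{Im}B_1\in\gamma S(\omega^2/\lambda^2)$. By (18) it contributes $O(\gamma^{1/3})$ to $\operatorname{Re}\langle B_1u,\dot u\rangle$. The real part contributes only through $[X,\operatorname{Re}B_1]\in S(\omega)$, which gives $O(1)$. ∎

The next proposition is proved in Section 6.

**Proposition 6.** $\operatorname{Im}\langle r,A_1u\rangle\ge c\gamma\|u\|_*^2-o(\gamma)$.

**5.2. Proof of Theorem 4.** Let $\mathsf d_0=\chi(\tau/\nu)/\tau\approx\nu^{-1}$ and $\mathcal E=\langle A_0\mathsf d_0^{1/2}U,\mathsf d_0^{1/2}U\rangle$. The multiplier $\mathsf d_0^{1/2}$ commutes with $\nabla$. Its commutators with the other terms of the symmetric system are bounded in $L^2$ by $C\|\nu^{-1/2}U\|$. The energy identity therefore reads

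$$\gamma\mathcal E=\operatorname{Re}\langle\pi,\mathsf d_0\mathsf p\phi\rangle_\Gamma+O(\gamma^{1/3}).\tag{23}$$

We split the boundary term by means of $\theta_0^2+\theta_1^2=1$.

On $\operatorname{supp}\theta_1$ the multiplier $\mathsf d_0\mathsf p$ coincides with some $\Theta\in S(1)$ that has $\operatorname{Re}\Theta\gtrsim\gamma/\omega$ everywhere. To get $\Theta$, replace $\nu^2$ by $\nu^2+\lambda\theta(2\nu^2/\lambda)$ in $\mathsf d_0$. Since $\mathsf X[\mathsf X,\Theta]\in S(\mathsf w^{-2})$ and $\|\mathsf w^{-1}\phi_1\|\lesssim\gamma^{1/3}$, relation (19) gives

$$\operatorname{Re}\langle\theta_1\pi,\mathsf d_0\mathsf p\phi_1\rangle\le-c\gamma\|\omega^{-1/2}\mathsf X\phi_1\|^2+O(\gamma^{2/3}).$$

For the other part put

$$\mathcal T=\langle\mathsf K\mathsf d_0^{1/2}\mathsf p\phi_0,\mathsf d_0^{1/2}\mathsf p\phi_0\rangle+\langle\mathsf k^{-1}\mathsf d_0^{1/2}\sigma\phi_0,\mathsf d_0^{1/2}\sigma\phi_0\rangle .$$

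Since $\operatorname{Re}(\mathcal D\bar{\mathsf p})=\gamma\mathsf K(|\mathsf p|^2+\sigma^2/\mu)$, the calculus with $\nu$ gives $\operatorname{Re}\langle\mathcal D\phi_0,\mathsf d_0\mathsf p\phi_0\rangle=\gamma\mathcal T+O(1)$. Moreover $|\mathsf d_0\mathsf p-iA_1|\lesssim\mathsf q$. By Lemma 5,

$$\operatorname{Re}\langle\theta_0\pi,\mathsf d_0\mathsf p\phi_0\rangle=\gamma\mathcal T-\operatorname{Im}\langle r,A_1u\rangle+O(\gamma^{2/3}).$$

Proposition 6 now turns (23) into

$$\mathcal E-\mathcal T+c\|u\|_*^2+c\|\omega^{-1/2}\mathsf X\phi_1\|^2\le o(1).\tag{24}$$

We claim that $\mathcal T\le\mathcal E+o(1)$. Let $W=\theta_0\mathsf d_0^{1/2}V$. By (12) and (18), $\|\lambda^{-1}\operatorname{div}W\|=o(1)$. Integrating $\partial_1\langle\mathsf KW_1,W_1\rangle$ over $0<y_1<1$ gives

$$\langle\mathsf KW_1,W_1\rangle_\Gamma=2\operatorname{Re}\langle\mathsf KW_1,\partial_2W_2+\partial_3W_3\rangle+o(1).$$

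The number $\mathsf k$ is the area spanned by the covectors $dy_1$ and $\xi$ in the metric $G^{-1}$. Hence $2|\operatorname{Im}\bar W_1(\xi_2W_2+\xi_3W_3)|\le\mathsf k\,\bar W\cdot GW$. By Gårding's inequality the right-hand side above is at most $\langle\mu GW,W\rangle+o(1)$.

The same argument applies to $\beta$, with $1$ in place of $\mu$. Finally, $\mathcal E$ is the sum of the energies of $\theta_0U$ and $\theta_1U$ up to $O(1/\gamma)$, since the frequency derivatives of $\theta_j$ are $O(1/\gamma)$. This proves the claim.

By (24), $\|u\|_*$ and $\|\omega^{-1/2}\mathsf X\phi_1\|$ are $o(1)$. Then $\mathcal T=o(1)$, and so $\mathcal E=o(1)$. System (12) expresses $\partial_1V_1$ and $\partial_1\beta_1$ through tangential derivatives and $F$. The trace inequality and (15) thus give $\|\mathsf w\phi_1\|\lesssim\mathcal E^{1/2}+\mathcal G/\gamma=o(1)$.

Since $\phi=\theta_0\phi_0+\theta_1\phi_1$, we conclude that $\mathcal N=o(1)$, a contradiction. ∎

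## 6. Analysis of the equation on the interface

We prove Proposition 6. Let $e_0>0$ be small; it is fixed at the end of §6.4.

If $A\in S(1)$ is real and slow, then $\|\omega^{-1/2}[X^2+Q,A]u\|\lesssim1$, and Lemma 5 remains true for $Au$. By a quadratic partition of unity in $e$, it suffices to treat two cases: $u$ is microlocalized in $\{e\ge e_0\}$, or in $\{e\le2e_0\}$. In both cases $u$ is also microlocalized in $\operatorname{supp}\theta_0$. Symbols need only be defined, and inequalities between them need only hold, on slightly larger sets. We cut them off outside these sets without further mention.

**6.1. Symmetrizers.** Write $\mathrm R=\operatorname{Re}(\dot u\bar u)$ and $\mathrm I=\operatorname{Im}(\dot u\bar u)$. Consider Hermitian forms with real coefficients,

$$\mathcal F=B|\dot u|^2+\tilde B|u|^2+D\,\mathrm R+A\,\mathrm I,\qquad B\in S(\omega^{-1}),\quad\tilde B\in S(\omega),\quad A,D\in S(1).$$

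Along solutions of the ordinary differential equation $u'=\dot u$, $\dot u'=Qu$, the derivative of $\mathcal F$ is

$$\mathcal F'=(B'+D)|\dot u|^2+(\tilde B'+DQ_r+2\gamma\tau A)|u|^2+(D'+2\tilde B+2BQ_r)\mathrm R+(A'+4\gamma\tau B)\mathrm I .\tag{25}$$

Let $\langle\mathcal F\rangle$ denote the quantized form evaluated on our pair $(u,\dot u)$. Since $\lambda\le\omega^2$, we have $i[X,A]-A'\in S(\mathsf m)$ whenever $A\in S(\mathsf m)$. The operator $iX$ is skew-adjoint, and $iX\dot u=Qu-r$. Hence

$$\langle\mathcal F'\rangle=2\operatorname{Re}\langle r,B\dot u\rangle+\operatorname{Re}\langle r,Du\rangle+\operatorname{Im}\langle r,Au\rangle+O(1).\tag{26}$$

As a form in $(\omega u,\dot u)$, $\mathcal F'$ has coefficients in $S(1)$. By Gårding's inequality, pointwise lower bounds for $\mathcal F'$ pass to $\langle\mathcal F'\rangle$ with error $O(1)$. We abbreviate $\mathcal F_*=\omega|u|^2+\omega^{-1}|\dot u|^2$.

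**6.2. A positive commutator.** For a slow symbol $\kappa>0$ put

$$\ell=\kappa L,\quad\underline\ell=\underline L/\kappa,\quad\mathsf t=\tfrac12(\ell+\underline\ell),\quad\mathsf s=\tfrac12(\ell-\underline\ell),\qquad\text{so that}\quad L\underline L=\mathsf t^2-\mathsf s^2 .\tag{27}$$

In §§6.2–6.3 we work in $\{e>0\}$ and take $\kappa=(\underline{\mathsf f}/\mathsf f)^{1/2}$. Then $\mathsf s'=0$ and $\mathsf t'=\pm Em^2$, where $E=\sqrt e$. We treat the plus sign. For the other one, change the signs of $B$ and $\tilde B$.

We measure $\tau,\sigma,\gamma,\dot u$ in units of $m$. Thus $m=1$, $\gamma\in[0,1]$, and the prime is $E\partial_{\mathsf t}$. Classical symbols in the rescaled $(\tau,\sigma)$ that depend smoothly on $(\mathsf f,\underline{\mathsf f},c_*,\mu,\gamma)$ give back symbols in the classes of §6.1. The weight $\hat\omega^2=1+\mathsf t^2+\mathsf s^2$ satisfies $e\omega^2\lesssim\hat\omega^2\lesssim\omega^2/e$.

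Let $M^2=\mathsf s^2+K_0$ and $\mathsf y=\mathsf t/M$. Let $\Xi(\mathsf y)$ be smooth, even and nondecreasing in $|\mathsf y|$, equal to $0$ for $|\mathsf y|\le2$ and to $1-\mathsf y^{-2}$ for $|\mathsf y|\ge3$. Set $\varrho=\Xi/\mathsf t^2$, $\varrho_1=M^{-4}\theta(\mathsf y/3)$ and

$$\mathcal M=\mathsf t(\varrho+K_1\varrho_1)\big(|\dot u|^2-Q_r|u|^2\big)+E(\varrho+2K_1\varrho_1)\,\mathrm R .$$

Let $\mathcal M'_0$ be $\mathcal M'$ without the term $4\gamma\tau B\,\mathrm I$. By (25), the contribution of $\varrho$ to $\mathcal M_0'/E$ is

$$\mathsf t^{-1}\partial_{\mathsf t}\Xi\,\big(|\dot u|^2-Q_r|u|^2\big)+2\varrho\,(c_*+\mathsf s^2)|u|^2+E\,\partial_{\mathsf t}\varrho\ \mathrm R .$$

Suppose $K_0$ is large. For $|\mathsf y|\ge3$ this expression is at least $(M^2-C)\,\mathsf t^{-4}(|\dot u|^2+\mathsf t^2|u|^2)$. For $2\le|\mathsf y|\le3$ it is at least $-CM^{-4}(|\dot u|^2+M^2|u|^2)$.

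For $|\mathsf y|\le3$ the contribution of $\varrho_1$ is

$$K_1M^{-4}\big(3|\dot u|^2+(\mathsf t^2+\mathsf s^2+c_*)|u|^2\big).\tag{28}$$

For $3\le|\mathsf y|\le6$ it is bounded by $CK_1M^{-4}(|\dot u|^2+M^2|u|^2)$. Choosing first $K_1$ and then $K_0$ large, we get

$$\mathcal M_0'\ge cE\,\hat\omega^{-4}\big(|\dot u|^2+(\mathsf t^2+\mathsf s^2+c_*)|u|^2\big)\qquad\text{wherever }\mathsf t^2+\mathsf s^2+c_*\ge0 .\tag{29}$$

On the support of $\varrho$ we have $L\underline L\gtrsim e\omega^2$. For fixed $e$, the remaining part of $B$ has order $-3$ and $D$ has order $-2$. This is why Lemma 5 will control the right-hand side of (26).

**6.3. The region $e\ge e_0$.** Here the rescaled parameters range over a compact set, and $\hat\omega\approx\omega$. For $\vartheta\in[1,2]$ let

$$\mathcal F=\mathcal M+2\vartheta A_1\mathrm I+\big(K_2\,\omega^{-2}\theta(\tau/c_0\omega)+\gamma D_*\big)\mathrm R .$$

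The symbol $D_*$ is positive. For large $\omega$ it is homogeneous of degree $-1$ and equals $2|\tau|/\mathsf t^2$ where $|\mathsf t|\ge|\mathsf s|$.

*Step 1: positivity outside a compact set.* By (21), for large $K_2$ and $\omega$ the $K_2$-term absorbs $2\vartheta A_1'\mathrm I$. It creates an error of size $K_2\omega^{-3}|\mathrm R|$ in $\{|\mathsf t|\le|\mathsf s|\}$, which (28) absorbs if $K_1\gg K_2$. So the part of $\mathcal F'$ without the factor $\gamma$ is positive definite for $\omega\ge R_0$, with $R_0$ independent of $\vartheta$.

The leading terms containing $\gamma$ are

$$\gamma\big[D_*|\dot u|^2+(4\vartheta\tau A_1+D_*Q_r)|u|^2+4\tau B\,\mathrm I\big].$$

Where $|\mathsf t|\ge|\mathsf s|$ we have, to leading order, $|B|\le1/|\mathsf t|$ and $Q_r\ge-\mathsf t^2$. The determinant of the bracket is then at least $8(\vartheta-1)\tau^2/\mathsf t^2$. Where $|\mathsf t|\le|\mathsf s|$, the leading part of $B$ vanishes and positivity follows from (21). Thus for each $\vartheta>1$,

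$$\mathcal F'>0\quad\text{and}\quad\mathcal F'\ge c\gamma\mathcal F_*\qquad\text{outside a compact set.}\tag{30}$$

*Step 2: the total increase along a line.* Write $\tau=\alpha_0\mathsf t+\alpha_1\mathsf s$, where $\alpha_0>0$. On a line $\mathsf s=\mathrm{const}$ the differential equation is

$$E^2\partial_{\mathsf t}^2u=\big(2iE\mathsf a-(\mathsf t-i\gamma\alpha_0)^2\big)u$$

with a complex constant $\mathsf a$. In the variable $x=(2i/E)^{1/2}(\mathsf t-i\gamma\alpha_0)$ this is Weber's equation. The parabolic cylinder functions $u_+=\mathrm U(\mathsf a,x)$ and $u_-=\mathrm U(-\mathsf a,ix)$ solve it, and their Wronskian is nonzero for every $\mathsf a$. As $\mathsf t\to\pm\infty$, the function $u_\pm$ behaves like a power of $|\mathsf t|$ times $\exp(\mp i(\mathsf t-i\gamma\alpha_0)^2/2E)$. Any solution independent of $u_\pm$ contains the opposite exponential [15, §§12.2, 12.9].

For a nonzero solution consider

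$$I(R)=\int\theta(\mathsf t/R)\,\mathcal F'\,d\mathsf t,$$

which is nondecreasing for large $R$.

Let $\gamma=0$ and $\vartheta=1$. The limit of $\mathcal F$ at $\pm\infty$ is $\pm\lim|\dot u+i|\mathsf t|u|^2/|\mathsf t|$. It vanishes only for multiples of $u_\pm$, so $I(\infty)>0$. By monotonicity and compactness, $I(R)>0$ for a single $R$, for all normalized solutions on all lines meeting $\{\omega\le R_0\}$. This persists for some $\vartheta>1$, which we now fix. On the other lines $\mathcal F'>0$ throughout.

If $\gamma>0$, every nonzero solution grows exponentially at one end at least, and (30) gives $I(\infty)=\infty$.

Choose $R_1$ so that the compact set in (30) lies in $\{|\mathsf s|<R_1\}$. By monotonicity and compactness again, there is a single large $R$ with $I(R)>0$ for all parameters, all $|\mathsf s|\le2R_1$ and all nonzero solutions.

*Step 3: correction on a compact set.* On each line, regard $\mathcal F'$ as a Hermitian matrix $\mathsf G(\mathsf t)$ on the two-dimensional space of solutions. With $\theta_R=\theta(\mathsf t/R)$, replace it by

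$$(1-\theta_R)\,\mathsf G+\theta_R\,\frac{\int\theta_R\mathsf G\,d\mathsf t}{\int\theta_R\,d\mathsf t}.$$

This matrix is positive definite everywhere, and its difference from $\mathsf G$ has compact support and integral zero. It is therefore the derivative of a form that is smooth in all parameters and equals $\mathcal F$ for $|\mathsf t|\ge2R$.

Glue this form to $\mathcal F$ with $\theta(\mathsf s/R_1)$, which is constant on the lines. The result differs from $\mathcal F$ only on a compact set and satisfies $\mathcal F'\ge c\gamma\mathcal F_*$ everywhere.

We return to the original units. The part of $B$ coming from $\varrho$ is timelike, by (18). The rest of $B$ lies in $S(\mathsf q/\omega)$, and $D$ and $A-2\vartheta A_1$ lie in $S(\mathsf q)$. By (26) and Lemma 5,

$$c\gamma\|u\|_*^2\le2\vartheta\operatorname{Im}\langle r,A_1u\rangle+O(\gamma^{2/3}).$$

This is Proposition 6 in the first case.

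**6.4. The region $e\le2e_0$.** By (20), $c_*+\sqrt{e_-}\ge c$ on $\{e\le3e_0\}$. In this subsection $c$ and $C$ do not depend on $e_0$, while the terms $O(\cdot)$ and $o(\cdot)$ may. For a large integer $N$ put

$$\mathcal S=\|e_+^Nm^2\omega^{-1}u\| .$$

**Lemma 7.** $\mathcal S^2\le Ce_0\gamma\|u\|_*^2+O(\gamma^{2/3})$.

*Proof.* Take $\mathcal F=e^{2N-3/2}\theta(\omega/e\lambda)\,\mathcal M$ for $e>0$ and $\mathcal F=0$ otherwise, with $K_0,K_1$ as in (29). Apart from the first factor, $n_0$ derivatives cost a power of $1/e$ that does not depend on $N$. So for large $N$ the form belongs to the class of §6.1, and the part of $B$ coming from $\varrho$ is timelike. By Lemma 5 the right-hand side of (26) is $O(\gamma^{2/3})$.

Since $c_*\ge c$ for $0<e\le3e_0$, inequality (29) gives

$$\mathcal F'\ge c\,e_+^{2N}m^4\omega^{-2}|u|^2-C(1+e_0\gamma)\mathcal F_* .$$

Here we used two more facts. The derivative of the cutoff is bounded by $C/e$. Where the cutoff is not $1$, we have $e_+^{2N}m^4\omega^{-2}\lesssim1$, because $em^4\lesssim\lambda^2$. Gårding's inequality finishes the proof. ∎

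We now regularize the change of variables (27). Let $\delta=\lambda^{-\epsilon}$ and

$$\alpha=(\mathsf f^2+\delta^2)^{1/2},\quad\underline\alpha=(\underline{\mathsf f}^2+\delta^2)^{1/2},\quad\kappa=(\underline\alpha/\alpha)^{1/2},\quad\hbar^2=\alpha\underline\alpha+e .$$

From now on $\ell,\underline\ell,\mathsf t,\mathsf s$ are defined with this $\kappa$. We have $|\ell'|,|\underline\ell'|\le(\alpha\underline\alpha)^{1/2}m^2$ and $\ell'\underline\ell'=em^4$. It follows that

$$\delta^2\le\hbar^2\le C(\delta+e_+),\quad\kappa^{\pm1}\le C\min(\hbar^{-1},\delta^{-1/2}),\quad|\mathsf t'|\le\hbar m^2,\quad\sqrt{e_-}\,m^2\le|\mathsf s'|\le Cm^2 .\tag{31}$$

With $c_2$ small, the slow symbol $\vartheta=\mathsf s'(\mathsf s'^2+c_2^2m^4)^{-1/2}$ therefore satisfies

$$|\vartheta|\le1-c,\qquad c_*m^2+\vartheta\mathsf s'\ge cm^2 .\tag{32}$$

The symbols built from these quantities are *rough*: their symbol estimates contain additional powers of $\delta^{-1}$, with exponents independent of $\epsilon$ and $N$. Only finitely many exponents occur. We fix $\epsilon$ so small that all these powers are at most $\lambda^{1/100}$, and then $N$ so large that $\delta^N\le\lambda^{-1}$.

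Each step of the calculus still gains $\lambda^{1/100}/\omega$. By Gårding's inequality, a rough symbol that is bounded pointwise defines a uniformly bounded operator. In particular, let $A$ be rough with $|A|\lesssim\omega$, and let $A_*$ be rough and bounded. Then the product symbol satisfies $\|(A_*A)u\|\le C\|Au\|+o(1)$. The same holds for $\dot u$ if $|A|\lesssim1$.

With $R$ large, consider the following sets and associated weights:

$$
\begin{aligned}
\mathcal Z_1&=\{|\mathsf t|\le2c_0m,\ \omega\le3\delta^{-2}m\},&\mathsf M&=(m^2+\mathsf s^2)^{1/2},\\
\mathcal Z_2^\pm&=\{\pm\mathsf t\ge-c_0m,\ \pm\tau\le c_0\omega,\ Rm\le\omega\le2\delta^{-2}m\},&\mathsf M&=m,\\
\mathcal Z_3&=\{|\tau|\le c_0\omega,\ \omega\ge\delta^{-2}m\},&\mathsf M&=\omega .
\end{aligned}
$$

A *cutoff* $\psi_i$ for $\mathcal Z_i$ is a product of smooth functions of the ratios $\mathsf t/m$, $\tau/\omega$, $\omega/m$, $\delta^2\omega/m$ that occur in its definition. It equals $1$ near $\mathcal Z_i$ and is supported where the defining constants are relaxed by a factor less than $3/2$. Let

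$$\mathsf g=(\delta^2\omega/m)^N+\gamma^{1/3}m^{-1/2}(\omega/m)^{5/2}.$$

This weight is bounded on the support of $\psi_2$.

**Lemma 8.** *For $\psi=\psi_1$, $\psi=\mathsf g\psi_2$ and $\psi=(m/\omega)\psi_3$, with the corresponding $\mathsf M$,*

$$\|\mathsf M\psi u\|+\|\psi\dot u\|\le C\mathcal S+O(\gamma^{1/3}).$$

*Proof. Coercivity.* We first show that functions $f$ microlocalized in one of the enlarged sets satisfy, up to negligible terms,

$$\operatorname{Re}\langle(X^2+Q)f,f\rangle\ge c\big(\|Xf\|^2+\|\mathsf Mf\|^2\big).\tag{33}$$

The errors of the calculus have size $\lambda^{1/100}\omega$, which is $o(\mathsf M^2)$ on these sets.

Near $\mathcal Z_3$, (33) follows from (21).

Near $\mathcal Z_1$ we use the commutator $i[X,\vartheta\mathsf s]$. Up to such errors it gives $\langle\vartheta\mathsf s'f,f\rangle\le(1-c)(\|Xf\|^2+\|\mathsf sf\|^2)$. Since $Q_r=c_*m^2+\mathsf s^2-\mathsf t^2$, (32) yields (33) if $c_0$ is small.

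Near $\mathcal Z_2^+$ we claim that $Q_r\ge cm^2$; the set $\mathcal Z_2^-$ is symmetric. By (21) we may assume $\tau<-2c_0\omega$. Then one of $L,\underline L$, say $L$, is below $-2c_0\omega$. Since $\mathsf t\ge-2c_0m$,

$$-L\underline L\ge|\ell|\,(|\ell|-4c_0m)\ge-4c_0^2m^2 .$$

This suffices if $c_*\ge c/2$. Otherwise $e_-\ge c^2/4$, so $\kappa\approx1$, and $-L\underline L\gtrsim\omega^2$ for large $R$.

*One step.* Let $\psi$ be a bounded rough symbol supported in one of the enlarged sets, with $|\psi|\lesssim m/\omega$ in the third case. Then $|\psi|/\mathsf M\lesssim\gamma^{-1/3}\omega^{-1/2}\mathsf q$, so $\|\mathsf M^{-1}\psi r\|=O(\gamma^{1/3})$ by Lemma 5. Also $\|\mathsf M^{-1}[Q,\psi]u\|=o(1)$.

Apply (33) to $\psi u$, and use $[X^2,\psi]=2X[X,\psi]-[X,[X,\psi]]$. We get

$$\|\mathsf M\psi u\|+\|\psi\dot u\|\le C\|\psi'u\|+C\|\mathsf M^{-1}\psi''u\|+O(\gamma^{1/3}).\tag{34}$$

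*Iteration.* Take nested cutoffs $\psi_{i,j}$, each equal to $1$ on the support of the previous one.

For $\mathcal Z_3$, apply (34) to $(m/\omega)^{1+2j}\psi_{3,j}$. The right-hand side at step $j$ is bounded by the left-hand side at step $j+1$. After $N$ steps it is $O(\gamma^{1/3})$, since $m/\omega\lesssim\delta^2$.

For $\mathcal Z_1$, (31) gives $|\psi_{1,j}'|+|\psi_{1,j}''|/m\lesssim\hbar m\psi_{1,j+1}$. Apply (34) to $\hbar^j\psi_{1,j}$ for $j\le2N$, and then to $\hbar^{2N+1}(m/\mathsf M)\psi_{1,2N+1}$. Here $\omega\lesssim\mathsf M/\hbar$, so the symbols on the last right-hand side are bounded by

$$C\hbar^{2N}m^2/\omega\le C(\delta^N+e_+^N)\,m^2/\omega .$$

This gives the bound $C\mathcal S+O(\gamma^{1/3})$.

For $\mathcal Z_2^\pm$, apply (34) to $\mathsf g\,(m/\omega)^j\psi_{2,j}$. Derivatives of the factor depending on $\mathsf t/m$ are supported in $\mathcal Z_1$ and have just been estimated. All other terms are bounded by the left-hand side at the next step. After $N$ steps the symbol is $\lesssim\gamma^{1/3}m^{-1/2}$, and $\gamma^{1/3}\|m^{1/2}u\|=O(\gamma^{1/3})$. ∎

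Put $\theta_*=\theta(\delta^2\omega/m)$, and define the multiplier

$$A=\theta_*\,\chi(\mathsf t/m)+(1-\theta_*)A_1 .$$

**Lemma 9.** $\langle(\tau A)u,u\rangle\ge c\|u\|_*^2-o(1)$.

*Proof.* Write $\chi=\chi(\mathsf t/m)$ and $\mathsf d=\chi/\mathsf t\approx(m+|\mathsf t|)^{-1}$. Set

$$D_0=(\kappa+\kappa^{-1})\,\mathsf d\gtrsim\omega^{-1},\qquad\Pi=\mathsf d\,(\ell^2/\kappa+\kappa\underline\ell^2)+D_0m^2 .$$

We have the identity

$$4\tau\chi=\mathsf d\,(\ell^2/\kappa+\kappa\underline\ell^2)+D_0L\underline L .\tag{35}$$

Let $\mathcal F_0=D_0\mathrm R+\vartheta\mathsf d\,(L-\underline L)|u|^2$. By (25) and (35), apart from terms containing $\mathsf d'$, the form $\mathcal F_0'+4\tau\chi|u|^2$ equals

$$\frac{\mathsf d}\kappa\Big[|\dot u|^2+2\vartheta\ell\,\mathrm R+(\ell^2+c_*m^2+\vartheta\ell')|u|^2\Big]+\kappa\mathsf d\Big[|\dot u|^2-2\vartheta\underline\ell\,\mathrm R+(\underline\ell^2+c_*m^2-\vartheta\underline\ell')|u|^2\Big].$$

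Now $\ell'=\mathsf s'+\mathsf t'$, $-\underline\ell'=\mathsf s'-\mathsf t'$ and $|\mathsf d'|\lesssim\hbar m\mathsf d$. The symbol $\hbar$ is small when $e_0$ is small and $\gamma$ is large. So (32) gives

$$\mathcal F_0'+4\tau\chi|u|^2\ge c\big(D_0|\dot u|^2+\Pi|u|^2\big).$$

Next let $D_1=(D_0\chi\tau-1)/\omega$. Then $|D_1|+|D_1'|/m\lesssim D_0$. From (35) and $(1-\chi^2)|\tau|\lesssim\Pi$ we obtain

$$D_1L\underline L\ge(4\tau^2-L\underline L)/\omega-C\Pi\ge c\omega-C'\Pi .$$

Hence, for small $c_3$, the form $\mathcal F_1=\mathcal F_0-c_3D_1\mathrm R$ satisfies $\mathcal F_1'+4\tau\chi|u|^2\ge c\mathcal F_*$.

By (21), the form $\mathcal F_2=c_3\omega^{-1}\mathrm R$ satisfies $\mathcal F_2'+4\tau A_1|u|^2\ge c\mathcal F_*$ for $\omega\ge\delta^{-2}m$.

Let $\mathcal F=\theta_*\mathcal F_1+(1-\theta_*)\mathcal F_2$. Where $\theta_*'\ne0$ we have $|\theta_*'|\lesssim\delta^4\omega$ and $D_0\lesssim\delta^{-5/2}/\omega$. The terms with $\theta_*'$ are thus bounded by $C\delta\mathcal F_*$, and

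$$\mathcal F'+4\tau A|u|^2\ge c\mathcal F_* .$$

This form has no $|\dot u|^2$-term and no $\mathrm I$-term. Its coefficients are smaller than those of §6.1 by a factor $\lambda^{1/100}/\omega$. So (26) and Gårding's inequality hold with errors $o(1)$. Its coefficient $D$ is $\lesssim\gamma^{-5/6}\mathsf q$, so $\langle r,Du\rangle=o(1)$ by Lemma 5. ∎

*End of the proof of Proposition 6.* The Weyl calculus gives

$$\operatorname{Im}\langle r,Au\rangle=2\gamma\langle(\tau A)u,u\rangle+\operatorname{Re}\langle\{X,A\}u,Xu\rangle+\tfrac12\langle\{Q_r,A\}u,u\rangle+o(1).$$

The differential of $A$ consists of three terms.

- The term with the differential of $\chi(\mathsf t/m)$ is supported in $\mathcal Z_1$.
- The term with the differential of $\theta_*$ is supported in $\mathcal Z_2^+\cup\mathcal Z_2^-$, in the part where $\mathsf g\ge1$.
- The term with the differential of $A_1$ is supported in $\mathcal Z_3$.

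For the first two terms, the brackets with $X$ and $Q_r$ are bounded by $Cm$ and $Cm^2$. For the third they are bounded by $Cm^2/\omega$ and $C\omega$. By Lemma 8, the two bracket terms are bounded by $C\mathcal S^2+O(\gamma^{2/3})$.

The symbol $A-A_1$ is supported in $\mathcal Z_2^+\cup\mathcal Z_2^-\cup\{\omega\le Rm\}$, and $\omega^{1/2}/\mathsf q\le\gamma^{-1/3}m\mathsf g$. By Lemmas 5 and 8, the same bound holds for $|\langle r,(A-A_1)u\rangle|$.

Lemmas 7 and 9 now yield

$$\operatorname{Im}\langle r,A_1u\rangle\ge(c-Ce_0)\,\gamma\|u\|_*^2-o(\gamma).$$

It remains to fix $e_0$ small. ∎

## 7. Well-posedness of the linearized problem in anisotropic Sobolev spaces

**Theorem 10.** *Let $\eta=\eta^a+\psi$ be a basic state, let $T'\le T$, and let $\mathbf g=(g,g_0)$ be smooth on $\{t\le T'\}$ and vanish in the past. Then there is a unique smooth $\zeta$ vanishing in the past with $\mathbb P'(\eta)\zeta=\mathbf g$ and $\zeta_1|_{\Gamma_+}=0$. For all $l\ge0$,*

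$$\|\zeta\|_l\le C_l\big(\|\mathbf g\|_{l+d}+\|\psi\|_{l+d}\|\mathbf g\|_d\big),\tag{36}$$

*where the norms of $\zeta$ and $\mathbf g$ are taken over $\{t\le T'\}$. The constant $C_l$ is independent of $T'$ and $\psi$, and involves finitely many derivatives of $\eta^a,\rho_*,S,b,\mathfrak J$.*

**7.1. The regularized problem.** Extend $\mathbf g$ so that it vanishes for $t\ge2T$. Modify the coefficients for $|t|\ge4T$ so that they do not depend on $t$ for $|t|\ge5T$. In (11) replace $\mathcal V$ by

$$\mathcal V_\varepsilon=1+\mathsf J(\mathcal V-1)\mathsf J,\qquad\mathsf J=\theta(t/2T)\,\theta(\varepsilon|D_{y'}|).$$

Consider the space of fields $w$ such that $w$, $\operatorname{div}w$, $Zw$ and $\phi$ are in $L^2$ and $w_1|_{\Gamma_+}=0$. The principal symmetric form of (10), (11) is

$$\int\big(\bar\beta\cdot G\beta+\mathsf c|\operatorname{div}w|^2\big)dy+\langle\mathcal V_\varepsilon\phi,\phi\rangle .$$

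It is coercive on this space modulo $\|w\|^2$, because $\mathcal V_\varepsilon-1$ is smoothing and $\|\phi\|_{H^{-1}}^2\lesssim\|w\|(\|w\|+\|\operatorname{div}w\|)$. Galerkin's method [10, Ch. 3, §8] gives a unique weak solution vanishing in the past. Differentiation in $t$ shows that it is smooth in time with values in this space.

It follows that $(\mathcal V_\varepsilon-1)\phi$ is smooth and has compact support in $t$. The lifted solution thus solves the symmetric system in (12) with the boundary condition

$$\pi+a_0\phi=g_\Gamma,\tag{37}$$

where $a_0>0$ and $g_\Gamma$ are smooth. For (37) the classical energy inequality holds on backward cones in the $(t,s)$-plane. The coefficient of $\partial_1$ is constant, so the inequality applies to difference quotients in $(t,s,y')$. Hence all tangential derivatives are locally in $L^2$.

Write $U^{I}=(\pi,V_1)$, and let $U^{II}$ consist of $w$ and the other components of $U$. The equations express $\partial_1U^I$ through tangential derivatives. The vector $U^{II}$ solves a symmetric hyperbolic system in $(t,s)$ alone, whose source contains only tangential derivatives of $U^I$. Using these two facts alternately shows that the solution is $C^\infty$.

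Finally, $\mathrm e^{-\gamma t}U\in H^l_*$ on the whole time axis for $\gamma\ge\gamma_l$, where $\gamma_l$ does not depend on $\varepsilon$ or $\psi$. To see this, carry out §§7.2–7.3 on $\{t\le t_1\}$ in plain $L^2$ norms. In place of Theorem 4, use the classical inequality $\gamma(\|U\|+\|\phi\|)\lesssim\|F\|+\|\mathsf pg_\Gamma\|$ for (37). The resulting bound depends on $\varepsilon$ through $g_\Gamma$, but not on $t_1$. So all the norms below are finite.

**7.2. Tangential derivatives.** We now estimate uniformly in $\varepsilon$. Let $\partial$ include $\partial_s$. Apply the operators of weight at most $l$ to $\theta(s)$ times the lifted solution, and multiply by $\mathrm e^{-\gamma t}$. Let $\mathcal N_l$ be the sum of the norms $\|\nu^{-1/2}\cdot\|$ of these derivatives of $(U,w)$, and of the boundary norms in $\mathcal N$ of the derivatives of $\phi$.

If $\theta(s)$ is replaced by another test function, the new norm is at most $C_l\mathcal N_l$. Indeed, translating the lifted solution in $s$ amounts to pulling it back by some $\Phi_{s_0}$. This operation commutes with $\nu$ and preserves the weights of derivatives. On $\Gamma$ it is bounded in our weighted norms, by interpolation for fixed $(\tau,\sigma)$. The same applies to $Y\mathsf J\phi$, which determines $\mathsf X\phi$ up to $R_{-1/2}\phi$.

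The lift of $\mathcal V_\varepsilon$ has the form (13), uniformly in $\varepsilon$. The symbols $X$ and $a$ are replaced by $\mathsf JX$ and $\mathsf J^2a+(1-\mathsf J^2)a_0$, where $\mathsf J\in[0,1]$ now denotes the principal symbol of the lifted mollifier. We cut off $\mathsf J$ for $|s|\ge3$ and make the coefficients independent of $s$ for large $|s|$. This has no effect on $\operatorname{supp}\theta(s)$.

Consider the set where the new $X$ and $b\cdot\xi$ vanish. There the left-hand side of (16) is positive. If $\mathsf J=0$, this follows from $a_0>0$. If $\mathsf J>0$, it follows from (14), (8) and $\mathsf J\ge\mathsf J^2$. The values of $\mathsf J,\mathsf J_t,\mathsf J_s$ range over a compact set. So (16) holds everywhere, uniformly in $\varepsilon$, after adding

$$K\big(\mathsf X^2/\lambda+(b\cdot\xi)^2/\lambda^2\big)$$

to $a$, with $K$ large.

We compensate for this term in $g_2$. It has the form $R_{-1/2}\mathsf X\phi+R_{-1}\operatorname{div}'(b\phi)+R_{-1}\phi$, and the lifted solution satisfies $\operatorname{div}'(b\phi)=\partial_s\phi$. For $\nu\le\lambda$ we have $\mathsf w^{-1}\nu/\lambda\lesssim\mathsf w$, and for $\nu\ge\lambda$ we have $\mathsf w\approx1$. With (17), the contribution of this term and of the remainders in (13) to $\mathcal G$ is at most $C_l\mathcal N_l$.

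Now apply Theorem 4 to the derivatives $\partial^\alpha$, $|\alpha|\le l$. An interior commutator with $j\ge1$ derivatives on a coefficient is bounded by $C_l(1+\|\psi\|_{j+d'})\mathcal N_{l+1-j}$, where $d'$ is fixed. This includes $[\partial^\alpha,Z]\pi$, since the tangential derivatives of $b_1$ are multiples of $\varsigma$.

Let $\mathcal V^{(j)}$ be a $j$-fold commutator of $\mathcal V_\varepsilon$ with $\partial$. By (13), $\mathcal V^{(1)}=R_{1/2}\mathsf X+R_0$. It acts on derivatives of order at most $l-1$, so by (17) it contributes at most $C_l\mathcal N_l$.

For $j\ge2$, the operator $\mathcal V^{(j)}$ maps $H^{3/2}(\Gamma)$ to $H^{1/2}(\Gamma)$ with norm $\lesssim1+\|\psi\|_{j+d'}$. To check this, transfer the vacuum problem to $\Omega^-$, extending $(\eta-\eta_0)|_\Gamma$ with a cutoff in $y_1$. A commutator of $\Lambda$ with $\partial$ is then a sum of products of the inverse of the elliptic operator and of its differentiated coefficients. Elliptic regularity and interpolation give the bound. Since $\mathsf w\gtrsim\lambda^{-1/4}$, these terms contribute at most $C_l(1+\|\psi\|_{j+d'})\mathcal N_{l+2-j}$.

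**7.3. Normal derivatives.** Here we follow the usual procedure for characteristic boundaries, as in [18, §8]. Let $\mathsf D=\varsigma^j\partial_1^{j+k}\partial^\alpha$ have weight at most $l$.

If $j\ge1$, then $\mathsf DU$ vanishes on the boundary, and the energy identity used for (23) has no boundary term. The commutator of $\mathsf D$ with $\partial_1$ is a multiple of $\varsigma^{j-1}\partial_1^{j-1+k}\partial^\alpha(\partial_1U^I)$. After substituting for $\partial_1U^I$, it has weight at most $l$.

If $j=0$ and $k\ge1$, the same substitution shows that $\mathsf DU^I$ has weight at most $l-1$ and $\partial\mathsf DU^I$ has weight at most $l$. We then use the energy identity with weight $\mathsf d_0$ for the subsystem satisfied by $\mathsf DU^{II}$.

In both cases the energy identity gains a factor $\gamma$, and the other commutators are bounded as in §7.2.

**7.4. The tame estimate.** Adding these estimates, we find, for $d$ large,

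$$\gamma^{1/3}\mathcal N_l\le C_l\mathcal N_l+C_{l,\gamma}\Big(\|\mathbf g\|_{l+d}+\|\psi\|_{l+d}\|\mathbf g\|_d+\sum_{i<l}(1+\|\psi\|_{l-i+d})\mathcal N_i\Big).$$

The constant $C_l$ does not depend on $\gamma$, $\varepsilon$ or $\psi$. Fix $\gamma$, depending on $l$, so that the first term on the right is absorbed at all levels up to $l$. Induction and interpolation then bound $\mathcal N_l$ by the right-hand side of (36). Since $\|w\|_{l-1}\le C_\gamma\mathcal N_l$, we get (36) after increasing $d$.

Letting $\varepsilon\to0$ gives existence. Any smooth solution solves the regularized problem with additional sources that tend to $0$ in $C^\infty$. It therefore satisfies (36), which gives uniqueness. ∎

## 8. Proof of the existence of smooth solutions

We use Moser's iteration, in a form close to [16]. Let $\mathsf P\psi=\psi-y_1\psi_1(t,1,y')\,(1,0,0)$, which enforces the condition on $\Gamma_+$. For $\psi$ vanishing in the past put

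$$\mathbb F(\psi)=\mathbb P(\eta^a+\mathsf P\psi)-\mathbb P(\eta^a).$$

Increase $d$ if necessary. For small $\|\psi\|_{2d}$, the product inequalities and elliptic regularity give

$$\|\mathbb F(\psi)\|_l\lesssim1+\|\psi\|_{l+d},\qquad\|\mathbb F'(\psi)\zeta\|_d\lesssim\|\zeta\|_{2d},\qquad\|\mathbb F''(\psi)(\zeta,\zeta)\|_d\lesssim\|\zeta\|_{2d}^2 .$$

Theorem 10 provides a right inverse of $\mathbb F'(\psi)$ satisfying (36).

Let $f=-\theta(t/T_1)\mathbb P(\eta^a)$ for $t>0$ and $f=0$ for $t<0$. Every norm of $f$ tends to $0$ with $T_1$. If $\mathbb F(\psi)=f$, then $\eta^a+\mathsf P\psi$ solves (7) on $[0,T_1]$.

Given $l\ge2d$, put $l_1=l+9d$, $l_2=2l_1+9d$ and $\Theta_{j+1}=\Theta_j^{3/2}$. Starting from $\psi_0=0$, define

$$f_j=f-\mathbb F(\psi_j),\qquad\mathbb F'(\psi_j)\zeta_j=f_j,\qquad\psi_{j+1}=\psi_j+S_{\Theta_j}\zeta_j .$$

Take $\Theta_0$ large, and then $T_1$ so small that $\|f\|_{l_2}\le\Theta_0^{-l_1}$. We claim that

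$$\|f_j\|_d\le\Theta_j^{-l_1},\qquad\|\psi_j\|_{l_2}\le\Theta_j^{5d}.\tag{38}$$

Assume this up to $j$. By (36), $\|\zeta_j\|_0\lesssim\Theta_j^{-l_1}$ and $\|\zeta_j\|_{l_2-2d}\lesssim\Theta_j^{5d}$. Hence $\|\psi_{j+1}-\psi_j\|_l\lesssim\Theta_j^{-9d}$, which keeps the iterates small in $H^l_*$. Moreover,

$$\|\psi_{j+1}\|_{l_2}\lesssim\Theta_j^{7d},\qquad\|f_{j+1}\|_d\lesssim\|\zeta_j-S_{\Theta_j}\zeta_j\|_{2d}+\|S_{\Theta_j}\zeta_j\|_{2d}^2\lesssim\Theta_j^{4d-2l_1}.$$

Since $l_1>8d$, these bounds give (38) for $j+1$. Thus $\psi_j$ converges in $H^l_*$ to a solution.

For any $l'$ we have $1+\|\psi_{j+1}\|_{l'}\le C_{l'}\Theta_j^{2d}(1+\|\psi_j\|_{l'})$. Therefore $\|\psi_j\|_{l'}\le C'_{l'}\Theta_j^{5d}$. By interpolation the sequence converges in every norm, so the solution is $C^\infty$.

Now let the data be of class $C^{2n_*}$. Take for $\eta^a$ the Taylor polynomial of degree $n_*$ in $t$. If $n_*$ is large, $\|f\|_{l_2}$ still tends to $0$ with $T_1$. Approximate $\eta^a,\rho_*,S,b,\mathfrak J$ and $f$ by smooth functions, keeping the linear constraints on $\eta^a$, $b$, $\mathfrak J$ and the vanishing of $f$ in the past.

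The solution of $\mathbb F(\psi)=f$ used no compatibility conditions, and $\Theta_0$ depends on finitely many derivatives of these functions. For large $n_*$ we thus obtain solutions bounded in $H^l_*$, with $T_1$ fixed. A weak limit solves (7). ∎

## 9. Proof of the uniqueness of a smooth solution

Let $\eta$ be the solution just constructed and $\eta+\zeta$ another one, with $l$ large. Their time derivatives at $t=0$ agree to high order, so $\zeta$, extended by zero, belongs to $H^{8d}_*$. By approximation, estimate (36) with $l=0$ holds for $\zeta$ at the state $\eta$.

Since $\mathbb P(\eta+\zeta)=\mathbb P(\eta)$, Taylor's formula and interpolation give

$$\|\zeta\|_0\lesssim\|\mathbb P'(\eta)\zeta\|_d\lesssim\|\zeta\|_{2d}^2\lesssim\|\zeta\|_0^{3/2}\|\zeta\|_{8d}^{1/2}$$

on $\{t\le T'\}$, uniformly in $T'\le T_1$, as long as $\|\zeta\|_0$ is small. The norm $\|\zeta\|_0$ is continuous in $T'$ and vanishes at $T'=0$. By this inequality it cannot take small positive values. Hence $\zeta=0$, and Theorem 1 is proved. ∎

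## 10. Proof of the ill-posedness of the linearized problem

We construct growing asymptotic solutions, following the method of [5, 7]. We use (10) and (11) without the lift. At a degenerate point the number $X_s$ in (14) equals the Poisson bracket $\{b\cdot\xi,X\}$, and it is nonzero when $\mathfrak e<0$. By the implicit function theorem, for every small $t_0>0$ there is a point $(y_0',\xi_0)$ where $b\cdot\xi_0=h\cdot\xi_0=0$ and (9) holds at time $t_0$.

Use the second equation in (10) to eliminate $\operatorname{div}w$ from $\beta$. We look for $(w,\pi)$ in the form $\exp(i\xi_0\cdot y'/\varepsilon^2)$ times a function of

$$\hat t=(t-t_0)/\varepsilon,\qquad\hat y_1=y_1/\varepsilon^2,\qquad\hat y'=(y'-y_0')/\varepsilon .$$

All operators, including $\Lambda$, expand in powers of $\varepsilon$. The terms of the expansions are differential operators with polynomial coefficients. The leading parts of $\varepsilon Z$ and $\varepsilon X$ are $i\mathsf z$ and $\mathsf x+X_t\hat t$, where $\mathsf z$ and $\mathsf x$ are real linear forms in $(\hat y',D_{\hat y'})$ with $i[\mathsf z,\mathsf x]=X_s$.

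Freeze the coefficients at the chosen point. Put $\hat\nabla=(\partial_{\hat y_1},i\xi_0)$ and $\tilde G=G-(\mathsf c+b\cdot Gb)^{-1}Gb\otimes Gb$. The leading problem, with general right-hand sides, is

$$(\mu G\partial_{\hat t}^2+\tilde G\mathsf z^2)w+\hat\nabla\pi=f,\qquad\hat\nabla\cdot w=f_0,\qquad\big(\pi+\mathsf K(\mathsf x+X_t\hat t)^2w_1+aw_1\big)\big|_{\hat y_1=0}=f_\Gamma .\tag{39}$$

After a metaplectic transformation, which preserves the Schwartz space, $\mathsf z$ is a coordinate and $\mathsf x=-X_sD_{\mathsf z}$. Let $\upsilon=-X_t/X_s$. By (14), $\mu\upsilon^2<1$.

For $\gamma_*>0$, let $\mathcal C$ be the space of finite sums

$$\exp\big((\gamma_*-i\upsilon\mathsf z)\hat t\big)\sum_j\hat t^jf_j,$$

where the $f_j$ are Schwartz functions on $\{\hat y_1\ge0\}$, or on its boundary for boundary data. This space is invariant under differential operators with polynomial coefficients. We claim that, for a suitable $\gamma_*$, problem (39) is solvable in $\mathcal C$ for all right-hand sides in $\mathcal C$, and has a nonzero homogeneous solution.

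For $c\ge0$ we have $|\mu(\gamma-i\upsilon\mathsf z)^2+c\mathsf z^2|\ge\mu(\operatorname{Re}\gamma)^2$. So the matrix operator in (39) and $\square=\mu\partial_{\hat t}^2+\mathsf z^2$ are invertible on $\mathcal C$. Since $b\cdot\hat\nabla=0$, the first equation gives $w=-\square^{-1}G^{-1}\hat\nabla\pi$ plus known terms.

The second equation is then an ordinary differential equation for $\pi$ in $\hat y_1$. It has a decaying solution for any boundary value, and this solution satisfies $\square\phi=\mathsf k\pi$ on the boundary, up to known terms. The boundary condition becomes a scalar equation for $\phi$. On functions $\exp((\gamma-i\upsilon\mathsf z)\hat t)f$, its operator acts as

$$P(\gamma)=X_s^2D_{\mathsf z}^2+(\gamma-i\upsilon\mathsf z)^2+\mathsf z^2/\mu+a/\mathsf K .$$

This is a harmonic oscillator with a complex centre. Its eigenvalues are

$$(2j+1)\sqrt{X_s^2/\mu-X_t^2}+\frac a{\mathsf K}+\frac{\gamma^2}{1-\mu\upsilon^2},\qquad j=0,1,2,\dots$$

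By (14) and (9), the first one vanishes at some $\gamma=\gamma_*>0$. The corresponding Gaussian gives the homogeneous solution.

By analytic Fredholm theory, $P(\gamma)^{-1}$ is meromorphic on the Schwartz space. The right-hand side $\hat t^j\exp((\gamma_*-i\upsilon\mathsf z)\hat t)f$ is then attained by the residue at $\gamma_*$ of

$$j!\,(\gamma-\gamma_*)^{-j-1}\exp\big((\gamma-i\upsilon\mathsf z)\hat t\big)P(\gamma)^{-1}f .$$

This proves the claim.

We can therefore solve the homogeneous problem (10), (11) as a formal power series in $\varepsilon$, with coefficients in $\mathcal C$ and a nonzero leading term. These coefficients decrease rapidly in all variables on $\{\hat t\le0\}$. Truncate the series at a high order, and multiply by a fixed cutoff equal to $1$ near $(t_0,0,y_0')$ and vanishing for $t\le0$ and near $\Gamma_+$.

The resulting $\zeta$ satisfies $\|\zeta\|_0\ge c\varepsilon^{5/2}$ on $\{t\le t_0\}$. For any prescribed $d$ and $j$, the truncation can be chosen so that $\|\mathbb P'(\eta)\zeta\|_d\le C\varepsilon^j$. Letting $\varepsilon\to0$ proves Theorem 3. ∎
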